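# LARGE DEVIATIONS OF GENERAL BIPARTITE DIMER MODELS

Claude

*Autonomous unpublished manuscript*

We prove the variational principle and the large deviation principle for the dimer model with fixed, flexible boundary conditions on a general periodic bipartite graph, in every dimension $d\ge2$. We also show that the entropy function is strictly concave in the interior of its domain.

In particular, domino tilings of $\mathbb Z^d$ have a limit shape in all dimensions. This was known for $d=2$ and $d=3$.

## 1. Introduction and results.

### 1.1. *Motivation and notation.*

A dimer configuration of a graph is a perfect matching. For a large finite piece of a periodic graph, one wants to know how many matchings there are and what a typical one looks like from far away. The answers depend on the boundary and are expected to come from a variational problem.

For dominoes in the plane, this was proved by Cohn, Kenyon and Propp [5]; for other planar graphs, see [9, 11, 15]. These works use a height function, which is not available without planarity. Chandgotia, Sheffield and Wolfram [4] replaced heights by divergence-free flows and solved the problem on $\mathbb Z^3$. Kenyon and Wolfram [10] treat all dimensions for a different model, in which each vertex has multiplicity tending to infinity. To our knowledge, the problem has remained open for $\mathbb Z^d$, $d\ge4$, and for general nonplanar lattices. We solve it here.

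The method shares its use of tilting with Aurzada and Dereich [3], who estimate the probability that a Lévy process stays in a narrow strip. They remove the drift by an Esscher transform, whose density is controlled by the constraint itself. They then show that the cost of confining the driftless process is governed by its variance. Our proof has two analogous steps, with the constraint that every vertex be covered exactly once.

Let $d\ge2$. Let $G$ be a connected simple bipartite graph on which $\mathbb Z^d$ acts freely, preserving colours, with finitely many orbits of vertices and edges. Let $\Delta$ be the maximal degree, and let $a_e>0$ be periodic edge weights. Fix an equivariant map $x$ from the vertices to $\mathbb Z^d$. Edges are written $e=bw$, with $b$ black and $w$ white, and we put
$$\xi_e=x(w)-x(b),\qquad \nabla_e v=v(w)-v(b).$$

A *fractional matching* is a nonnegative edge function with sum $1$ at every vertex. Let $\Phi$ be the polytope of periodic fractional matchings. We assume that some $\varphi^*\in\Phi$ is strictly positive. The *current* of $\varphi\in\Phi$ is
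$$s(\varphi)=\sum_{e=bw:\,x(b)=0}\varphi_e\xi_e,$$
and we set $\mathcal N=s(\Phi)$. The point $s(\varphi^*)$ is interior to $\mathcal N$. Indeed, one may add to $\varphi^*$ a small multiple of the periodized alternating sum of the edges of a path from $b$ to any translate of $b$.

A translation invariant law $\nu$ on perfect matchings of $G$ has edge probabilities $\varphi^\nu\in\Phi$ and specific entropy $h(\nu)$. Define
$$\operatorname{ent}(s)=\max\Big\{h(\nu)+\sum_{x(b)=0}\varphi^\nu_e\log a_e:\ s(\varphi^\nu)=s\Big\},\qquad P(\mu)=\max_{s\in\mathcal N}\,(\operatorname{ent}(s)+\mu\cdot s).$$
Every $s\in\mathcal N$ occurs, since the extreme points of $\Phi$ are periodic perfect matchings. The function $\operatorname{ent}$ is bounded, concave and upper semicontinuous. It is therefore continuous on the polytope $\mathcal N$ ([12], Theorem 10.2).

Let $B_\ell$ be the set of black vertices with $x(b)\in[0,\ell)^d$. We use two classical facts about shifts of finite type ([13], Chapters 3 and 4).

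- The first is the identity
$$P(\mu)=\lim_{\ell\to\infty}\ell^{-d}\log\sum_M\prod_{e\in M}a_ee^{\mu\cdot\xi_e},\tag{1}$$
where $M$ runs over the restrictions to $B_\ell$ of perfect matchings of $G$.
- The second is the Lanford–Ruelle theorem. An *equilibrium state*, that is, an invariant law maximizing entropy plus mean log-weight, is a Gibbs measure. In particular, an almost sure property holds, almost surely, for all admissible finite modifications of the configuration.

Section 1.2 describes the boundary conditions and Section 1.3 states the results. Section 2 gives examples. Sections 3–6 contain the ingredients of the proof, and Section 7 assembles them.

### 1.2. *Flexible boundary conditions.*

Let $R\subset\mathbb R^d$ be a bounded connected open set with Lipschitz boundary. Let $G_L$ be finite induced subgraphs of $G$ with the following properties as $L\to\infty$:

- for each compact $K\subset R$, eventually $G_L$ contains all vertices $z$ with $x(z)\in LK$;
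- $\operatorname{dist}(x(z)/L,R)\to0$ uniformly over the vertices $z$ of $G_L$;
- $G_L$ has a perfect matching $\tau=\tau_L$.

A *choice* is a nonnegative function $f$ on the edges of $G_L$ with sum $1$ at every black vertex. Its *excess* at a white vertex is $\operatorname{exc}_f(w)=\sum_{e\ni w}f_e-1$. For every vertex function $v$,
$$\sum_e(f_e-\tau_e)\nabla_ev=\sum_wv(w)\operatorname{exc}_f(w).\tag{2}$$
Put $\|f\|=L^{-d}\sum_e|f_e|$. Let $J_f$ be the vector measure that places mass $L^{-d}f_e\xi_e$ at $x(b)/L$ for each $e=bw$. These measures lie in a fixed weakly compact set.

We assume that $J_{\tau_L}$ converges weakly, as it does along a subsequence. Passing to the limit in the vertex constraints shows that the limit has a density $s^\tau:R\to\mathcal N$, which is divergence-free in $R$. By (2), the currents of other matchings of $G_L$ can only accumulate in
$$\mathcal A=\Big\{s\in L^\infty(R;\mathcal N):\ \int_R(s-s^\tau)\cdot\nabla u=0\text{ for all }u\in C^\infty(\mathbb R^d)\Big\}.$$
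This is the set of divergence-free fields with the prescribed boundary flux.

Following [4], we call the boundary condition *flexible* if there is $s^0\in\mathcal A$ such that $\operatorname{dist}(s^0,\partial\mathcal N)$ is essentially bounded away from $0$ on every compact subset of $R$. The fixed-boundary theorem in [4] has a hypothesis of the same kind.

### 1.3. *Main results.*

For continuous $\mu:\mathbb R^d\to\mathbb R^d$, let
$$Z_L(\mu)=\sum_M\ \prod_{e=bw\in M}a_e\,e^{\mu(x(b)/L)\cdot\xi_e},$$
where the sum is over perfect matchings of $G_L$. Let $\mathbb P_L^\mu$ be the corresponding probability measure. The dimer model is $\mathbb P_L=\mathbb P^0_L$. Put
$$\operatorname{Ent}(s)=\int_R\operatorname{ent}(s),\qquad\Lambda(\mu)=\max_{s\in\mathcal A}\Big(\operatorname{Ent}(s)+\int_R\mu\cdot s\Big).$$

Two propositions underlie the proof. The first uses an Esscher transform with a space-dependent parameter $\nabla u$.

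**Proposition 1.1.** *For every continuous $\mu$,*
$$\limsup_{L\to\infty}L^{-d}\log Z_L(\mu)\le\inf_{u\in C^\infty(\mathbb R^d)}\int_R\big(P(\mu+\nabla u)-s^\tau\cdot\nabla u\big)=\Lambda(\mu).$$

The second treats the driftless case.

**Proposition 1.2.** *Consider a bipartite graph with $n$ vertices of each colour, degrees at most $\Delta$ (where $\Delta\ge2$), weights $a_e>0$ and dimer partition function $Z$. Let $Y=(Y_b)$ be a random selection of one edge at each black vertex, with arbitrary joint law and Shannon entropy $H(Y)$. Let $N_w$ be the number of selected edges at $w$. If $\mathbb EN_w=1$ for all $w$, then, for $0<\eta\le1/2$,*
$$\log Z\ge H(Y)+\mathbb E\sum_b\log a_{Y_b}-\log(1/\eta)\sum_w\mathbb E|N_w-1|-3\Delta\eta n.$$

The condition $\mathbb EN_w=1$ takes the place of the martingale property in [3]. Since $\mathbb E|N_w-1|\le\operatorname{Var}N_w$, the cost of imposing all constraints exactly is again controlled by a variance.

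To reach the bound of Proposition 1.1, we sample nearly optimal invariant laws independently in small cubes. The resulting selection has few defects, but it has a drift. We show in Section 5 that this drift can be removed by changing $o(L^d)$ edges. Proposition 1.2 then turns the selection into a count of true matchings. This leads to the main theorem.

**Theorem 1.3.** *Suppose that the boundary condition is flexible. Then*
$$\lim_{L\to\infty}L^{-d}\log Z_L(\mu)=\Lambda(\mu)\tag{3}$$
*for every continuous $\mu$. Under $\mathbb P_L$, the current $J_M$ satisfies the large deviation principle in the weak topology with speed $L^d$. The rate function is $\max_{\mathcal A}\operatorname{Ent}-\operatorname{Ent}(s)$ on $\mathcal A$ and $+\infty$ elsewhere.*

**Theorem 1.4.** *The function $\operatorname{ent}$ is not affine on any nondegenerate segment that meets the interior of $\mathcal N$.*

Thus $J_M$ concentrates exponentially on the maximizers of $\operatorname{Ent}$. Two maximizers agree almost everywhere on the set where one of them is interior to $\mathcal N$. For a general graph, we do not prove that they also agree on the remaining set. For $\mathbb Z^d$ we do.

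## 2. Examples.

### 2.1. *Dominoes in every dimension.*

Let $G$ be the nearest-neighbour graph on $\mathbb Z^d$, with unit weights and the action of the even sublattice.

**Corollary 2.1.** *Let $d\ge3$ and let the boundary condition be flexible. Then $\operatorname{Ent}$ has a unique maximizer $\hat s$ in $\mathcal A$. For every neighbourhood $\mathcal U$ of $\hat s$, there is $c>0$ such that $\mathbb P_L(J_M\notin\mathcal U)\le e^{-cL^d}$ for large $L$.*

The case $d=3$ is due to [4].

### 2.2. *Other lattices.*

Theorems 1.3 and 1.4 apply to the diamond and body-centred cubic lattices, with arbitrary positive periodic weights. They also apply to nonplanar graphs in two dimensions, such as $\mathbb Z^2$ with added knight's moves. All these graphs are regular, so $\varphi^*$ can be taken constant.

### 2.3. *Permutations with restricted movement.*

For finite nonempty $A\subset\mathbb Z^d$, the permutations $\pi$ of $\mathbb Z^d$ with $\pi(y)-y\in A$ for all $y$ form a shift of finite type, studied in [14].

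**Corollary 2.2.** *For every $A$ and $d$, let $p_N$ be the number of such permutations that commute with the translations in $N\mathbb Z^d$. Then $N^{-d}\log p_N$ converges to the topological entropy of the shift.*

## 3. Esscher term.

**Proof of Proposition 1.1.** We first show that
$$\limsup_{L\to\infty} L^{-d}\log Z_L(\mu)\le\int_RP(\mu).\tag{4}$$
Fix $\ell$ and a compact $K\subset R$, and consider the cubes of the $\ell$-grid that lie in $LK$. By compactness, a pattern on $B_\ell$ that extends to a sufficiently large neighbourhood extends to all of $G$. Hence, for large $L$, a matching of $G_L$ restricts on each of these cubes to one of the patterns in (1).

Bound $Z_L(\mu)$ by the product of the pattern sums, with a constant factor for each remaining black vertex. The convergence in (1) is locally uniform, by convexity. Letting $L\to\infty$, then $\ell\to\infty$ and $K\uparrow R$, gives (4).

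Now let $u$ be smooth and put $U(z)=Lu(x(z)/L)$. Then
$$\nabla_eU=\nabla u(x(b)/L)\cdot\xi_e+O(1/L).$$
By (2), the sum $\sum_{e\in M}\nabla_eU$ is the same for all matchings $M$ of $G_L$. The density of the transform is therefore determined by the boundary condition, and
$$\log Z_L(\mu)=\log Z_L(\mu+\nabla u)-L^d\int_Rs^\tau\cdot\nabla u+o(L^d).$$
Together with (4), this gives the inequality.

Finally, the integral to be minimized equals
$$\max_{s\in L^\infty(R;\mathcal N)}\Big(\operatorname{Ent}(s)+\int_R\mu\cdot s+\int_R(s-s^\tau)\cdot\nabla u\Big).$$
The set $L^\infty(R;\mathcal N)$ is convex and weakly compact. The functional $\operatorname{Ent}$ is concave and $L^1$-continuous, hence weakly upper semicontinuous. By the minimax theorem, we may exchange $\inf_u$ and $\max_s$. The inner infimum is then $-\infty$ unless $s\in\mathcal A$. □

## 4. Stable polynomial arguments.

We prove Proposition 1.2 by Gurvits' capacity induction [7], with a penalty for defects added. Related refinements of his inequality appear in [2].

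A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane. We use the following facts; see [16].

- Differentiation, and setting a variable equal to a real number, map stable polynomials to stable polynomials or to zero.
- If a stable polynomial has degree at most $\Delta$ in $t$, then replacing $t^k$ by $e_k(t^{(1)},\dots,t^{(\Delta)})/\binom\Delta k$ gives a stable polynomial. Here $e_k$ is the elementary symmetric polynomial. This is the Grace–Walsh–Szegő theorem.

**Proof of Proposition 1.2.** Number the white vertices $1,\dots,n$. The polynomial
$$p(t)=\prod_b\sum_{e=bw}a_et_w$$
is stable, and $Z$ is its coefficient of $t_1\cdots t_n$. Let $T_j$ multiply the coefficient of $t_j^k$ by
$$c_k=\eta^{k-1}\,\frac{k+(\Delta-k)\eta^2}{1+(\Delta-1)\eta^2},\qquad0\le k\le\Delta.$$
Then $c_1=1$ and $\eta^{|k-1|}\le c_k\le\Delta\eta^{|k-1|}$. Up to a positive constant, $T_j$ is the above replacement evaluated at $(t_j/\eta,\eta t_j,\dots,\eta t_j)$. It therefore preserves stability.

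Let $q_j(t_{j+1},\dots,t_n)$ be the coefficient of $t_1\cdots t_j$ in $T_{j+1}\cdots T_np$, and put
$$\kappa_j=\inf_{t>0}\frac{q_j(t)}{t_{j+1}\cdots t_n}.$$
Thus $\kappa_n=Z$. We claim that $\kappa_{j-1}\le(1+3\Delta\eta)\kappa_j$.

Let $r$ be the coefficient of $t_1\cdots t_{j-1}$ in $T_{j+1}\cdots T_np$, so that $q_{j-1}=T_jr$. Fix positive $t_{j+1},\dots,t_n$ and write $r=\sum_k\alpha_kt_j^k$. Then $q_j=\alpha_1$. This polynomial in $t_j$ is zero or real-rooted, and its coefficients are nonnegative. So $(\alpha_k)$ is log-concave without internal zeros.

If $\alpha_0\alpha_2>0$, take $t_j=\alpha_1/\alpha_2$. Then $\alpha_kt_j^{k-1}\le\alpha_1$ for all $k$, and
$$\frac{q_{j-1}}{t_j}\le\alpha_1\sum_kc_k\le(1+3\Delta\eta)\alpha_1.$$
If $\alpha_0=0$, let $t_j\to0$. If $\alpha_0>0=\alpha_2$, let $t_j\to\infty$. In both cases $q_{j-1}/t_j\to\alpha_1$. This proves the claim.

It remains to bound $\kappa_0$, which is an infimum over all Esscher transforms of the penalized model. Jensen's inequality gives
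$$\log\frac{q_0(t)}{t_1\cdots t_n}\ge H(Y)+\mathbb E\sum_b\log a_{Y_b}+\sum_w\mathbb E\log c_{N_w}+\sum_w\mathbb E(N_w-1)\log t_w.$$
The last sum vanishes because there is no drift. The lower bound on $c_k$ completes the proof. □

## 5. Removing the drift.

Let $\varphi:R\to\Phi$ be measurable. Its *discretization* is the following choice. At $b$, it is the average of $\varphi$ over $(x(b)+[0,1)^d)/L$, provided this cell lies in $R$ and all edges at $b$ lie in $G_L$. At other black vertices it equals $\tau$.

The next result replaces the patching theorem of [4], which rests on Hall's marriage theorem.

**Proposition 5.1.** *Let the boundary condition be flexible, and let $s\in\mathcal A$. Let $g_L$ be choices such that either*

(a) *$J_{g_L}\to s$, and for each compact $K\subset R$, the excess of $g_L$ eventually vanishes in $LK$; or*

(b) *$g_L$ is the discretization of some $\varphi$ with $s(\varphi(y))=s(y)$ for almost every $y$.*

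*Then there are fractional matchings $f_L$ of $G_L$ with $\|f_L-g_L\|\to0$.*

A *cutoff* is a function $\chi\in C_c^\infty(R)$ with values in $[0,1]$. We write $\chi_e=\chi(x(b)/L)$. A sequence of choices $g'_L$ is *balanced for $\chi$, with limit $s'$*, if the following holds on a neighbourhood of $\operatorname{supp}\chi$: the excess is $O(1/L)$ uniformly, and $J_{g'_L}$ converges to a bounded divergence-free field $s'$.

In both cases of the proposition, for every cutoff $\chi$ and $\varepsilon>0$, there is a balanced $g'_L$ with
$$\limsup_{L\to\infty}\|\chi(g_L'-g_L)\|\le\varepsilon,\qquad\int_{\operatorname{supp}\chi}|s'-s|\le\varepsilon.\tag{5}$$
In case (a), take $g'_L=g_L$. In case (b), evaluate a mollification of $\varphi$ at the points $x(b)/L$ near $\operatorname{supp}\chi$.

A *potential* is a vertex function $v_L$ on $G_L$ such that
$$\nabla_ev_L=0\ \text{ for }e\in\tau_L,\qquad\sum_e(\nabla_ev_L)^+\le L^{d-1}.$$
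Composing a potential with a nondecreasing $1$-Lipschitz function gives a potential. For each vertex orbit, we regard $v_L$ as a step function of $x/L$.

**Lemma 5.2.** *Let $v_L$ be potentials with $|v_L|\le k$. Along a subsequence, all these step functions converge in $L^1_{\rm loc}(R)$ to one function $v\in BV(R)$. If $g'_L$ is balanced for $\chi$ with limit $s'$, and $s\in\mathcal A$, then along this subsequence*
$$\limsup L^{1-d}\Big|\sum_e\chi_eg'_{L,e}\nabla_ev_L\Big|\le C\int_R(1-\chi)\,d|Dv|+k\int|s'-s|\,|\nabla\chi|,\tag{6}$$
*where $C$ depends only on $G$.*

**Proof.** Put $f=\chi g'_L+(1-\chi)\tau$. By (2), the sum in (6) equals $\sum_wv_L(w)\operatorname{exc}_f(w)$. The function $L\operatorname{exc}_f$ is bounded and is supported near $\operatorname{supp}\chi$.

First take $g'_L=\varphi^*$ near $\operatorname{supp}\chi$. Then
$$\sum_w|\operatorname{exc}_f(w)|\le CL^{d-1}\Big(\int|\nabla\chi|+o(1)\Big).$$
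Since $\varphi^*>0$ and $|y|=2y^+-y$, it follows that
$$\sum_e\chi_e|\nabla_ev_L|\le CL^{d-1}\Big(1+k\int|\nabla\chi|+o(1)\Big).$$
Because $G$ is connected, vertices in equal or adjacent cells are joined by paths of bounded length. So the step functions have locally bounded variation, uniformly in $L$, and they differ from each other by $O(1/L)$ in $L^1_{\rm loc}$. The Lipschitz boundary allows cutoffs $\chi\uparrow1$ with $\int|\nabla\chi|$ bounded. Compactness in $BV$ [1] gives the first assertion.

Now let $g'_L$ be general. For smooth $\psi$, (2) gives
$$L^{1-d}\sum_w\psi(x(w)/L)\operatorname{exc}_f(w)\to\int\chi\,(s'-s^\tau)\cdot\nabla\psi=-\int\psi\,(s'-s^\tau)\cdot\nabla\chi.$$
Since $L\operatorname{exc}_f$ is bounded and $v_L\to v$ in $L^1_{\rm loc}$, the normalized sum in (6) tends to $-\int v\,(s'-s^\tau)\cdot\nabla\chi$.

Put $\theta=s-s^\tau$. For $\psi\in C^\infty(\mathbb R^d)$, the definition of $\mathcal A$, applied to $\psi$ and to $\chi\psi$, yields
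$$\int_R\psi\,\theta\cdot\nabla\chi=\int_R(1-\chi)\,\theta\cdot\nabla\psi.$$
On a Lipschitz domain, there are such $\psi_j$ with $\psi_j\to v$ in $L^1(R)$ and $\int_R|\nabla\psi_j|\to|Dv|(R)$; see [1]. Hence
$$\Big|\int v\,\theta\cdot\nabla\chi\Big|\le\|\theta\|_\infty\int_R(1-\chi)\,d|Dv|,$$
and (6) follows. □

Flexibility is used only in the next lemma.

**Lemma 5.3.** *Let $v_L$ be potentials with median $0$ over the white vertices. Then*
$$\lim_{k\to\infty}\limsup_{L\to\infty}L^{-d}\,\#\{z:|v_L(z)|>k\}=0.$$

**Proof.** Suppose not. Then, along a subsequence, there are $k_L\to\infty$ such that at least $cL^d$ white vertices have $v_L>k_L$, or that many have $v_L<-k_L$. Let $\tilde v_L$ be $v_L/k_L$ truncated to $[0,1]$ in the first case and to $[-1,0]$ in the second. Then
$$\sum_e(\nabla_e\tilde v_L)^+=o(L^{d-1}).$$
The limit $\tilde v$ given by Lemma 5.2 is not constant, since $\tilde v_L=0$ at half of the white vertices or more.

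Choose a measurable $\varphi^0:R\to\Phi$ with current $s^0$ and $\varphi^0\ge c'\operatorname{dist}(s^0,\partial\mathcal N)\,\varphi^*$. To do so, write $s^0=(1-t)s'+t\,s(\varphi^*)$ with $t=c'\operatorname{dist}(s^0,\partial\mathcal N)$ and $s'\in\mathcal N$, and lift $s'$ to $\Phi$.

Fix a compact $K\subset R$. All sufficiently fine mollifications of $\varphi^0$ are at least some $c_K>0$ on $K$. Apply (6) to them, with $s=s^0$ and $\chi=1$ on $K$. Since the positive parts are negligible,
$$c_K\limsup L^{1-d}\sum_{x(b)\in LK}|\nabla_e\tilde v_L|\le C\int_R(1-\chi)\,d|D\tilde v|+\int|s'-s^0|\,|\nabla\chi|,$$
where $s'$ is now the mollification of $s^0$. Let the mollification radius tend to $0$, and then let $\chi\uparrow1$. The left-hand side must vanish for every $K$. Hence $D\tilde v=0$, which is impossible because $R$ is connected. □

**Proof of Proposition 5.1.** Suppose that, for some $\varepsilon>0$ and along a subsequence, the compact convex set
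$$\mathcal K_L=\{f\text{ a choice}:\ \|f-g_L\|\le\varepsilon\}$$
contains no fractional matching. Separate its image under $f\mapsto\operatorname{exc}_f$ from $0$. This gives a function $v_L$ on the white vertices, which we extend to be constant along the edges of $\tau_L$. By (2),
$$\max_{f\in\mathcal K_L}\sum_ef_e\nabla_ev_L=-c_L<0.$$
Shift $v_L$ to have median $0$, and scale it so that
$$\max\Big\{c_L,\ \sum_e(\nabla_ev_L)^+\Big\}=L^{d-1}.\tag{7}$$
Then $v_L$ is a potential.

Let $\gamma$ be a choice that selects, at each black vertex, an edge maximizing $\nabla_ev_L$. Each such maximum is nonnegative, so
$$\sum_e\gamma_e\nabla_ev_L\ge\Delta^{-1}\sum_e(\nabla_ev_L)^+.$$

Fix $\varepsilon'>0$. Call a black vertex *bad* if $|v_L|>k$ at one of its neighbours. By Lemma 5.3, the bad vertices have arbitrarily small density when $k$ is large. Let $v_L^k$ be $v_L$ truncated to $[-k,k]$, and pass to the subsequence of Lemma 5.2. Choose $\chi$ close to $1$, and then choose $g'_L$ as in (5). Put
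$$f=\gamma\ \text{ at bad vertices},\qquad f=\chi g_L'+(1-\chi)\tau\ \text{ elsewhere}.$$
At every black vertex, $\sum f_e\nabla_ev_L\ge\sum\chi_eg'_{L,e}\nabla_ev^k_L$. By (5) and (6), we can thus arrange that, for large $L$,
$$\|f-g_L\|\le\varepsilon/2,\qquad\sum_ef_e\nabla_ev_L\ge-\varepsilon'L^{d-1}.$$

There is $t\in(0,1)$, independent of $\varepsilon'$ and $L$, such that $(1-t)f+t\gamma\in\mathcal K_L$. Therefore
$$c_L+\frac t\Delta\sum_e(\nabla_ev_L)^+\le\varepsilon'L^{d-1}.$$
For $\varepsilon'<t/\Delta$, this contradicts (7). □

## 6. Strict concavity.

We use the swapping of infinite paths from [4], which goes back to the cluster swapping of [15]. Proposition 5.1 supplies the rewiring needed on a general graph.

**Proof of Theorem 1.4.** Suppose that $\operatorname{ent}$ is affine on a nondegenerate segment meeting $\operatorname{int}\mathcal N$. Take a supergradient $-\mu$ at a point of $\operatorname{int}\mathcal N$ inside the segment, and replace $a_e$ by $a_ee^{\mu\cdot\xi_e}$. The set $\mathcal S$ of currents of equilibrium states is then compact and convex, and it contains the segment. Ergodic components of equilibrium states are equilibrium states. Hence every extreme point of $\mathcal S$ is the current of an ergodic one.

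*Step 1: Velocities.* For a matching $M$, write $M(b)$ for its edge at $b$. A pair $(M,M')$ defines a permutation $\pi$ of the black vertices: follow $M$, then $M'$. Put $D(b)=x(\pi b)-x(b)$.

Let the pair have an invariant law. Moving the root from $b$ to $\pi b$ preserves the measure on configurations with a black root in the cell $0$, because $\pi$ is an equivariant bijection. By Birkhoff's theorem, almost surely, for every $b$,
$$V(b)=\lim_{n\to+\infty}\frac{x(\pi^nb)-x(b)}n=\lim_{n\to-\infty}\frac{x(\pi^nb)-x(b)}n\quad\text{exists}.\tag{8}$$
If a bounded equivariant function $\sigma(b)$ is constant on the orbits of $\pi$, then
$$\mathbb E\sum_{x(b)=0}\sigma(b)\big(\xi_{M(b)}-\xi_{M'(b)}\big)=\mathbb E\sum_{x(b)=0}\sigma(b)D(b)=\mathbb E\sum_{x(b)=0}\sigma(b)V(b).\tag{9}$$

*Step 2: Swapping.* Let $M$ and $M'$ be independent, with ergodic equilibrium laws of currents $s_1$ and $s_2$. On each orbit with $V\ne0$, exchange $M$ and $M'$ according to an independent fair coin. The new pair has an invariant law and the same total weight.

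Each exchanged orbit is infinite, so each of its pieces in a cube reaches the boundary. The old pair in a cube is therefore determined by the new pair and by the old pair in a boundary layer of bounded width. Hence the specific entropy has not decreased. It follows that the new law is an equilibrium state for the system of pairs, and that both its marginals are equilibrium states.

We claim that both new matchings almost surely have asymptotic current $\bar s=(s_1+s_2)/2$. The sum of their currents is unchanged, so we consider the difference over $B_L$.

The orbits with $V=0$ contribute $o(L^d)$. This follows from the ergodic theorem and from (9), with $\sigma$ equal to $\mathbb 1_{\{V=0\}}$ times the indicator of an arbitrary invariant event.

The other orbits contribute a sum of independent centred terms, given the old pair. Its second moment is at most
$$C\,\mathbb E\sum_{b\in B_L,\,V(b)\ne0}\#(\text{orbit of }b\cap B_L).$$
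An orbit with $V\neq0$ has $O(L)$ points within distance $CL$ of a given one of its points. Since $d\ge2$, stationarity and dominated convergence show that the second moment is $o(L^{2d})$. The claim follows.

In particular, the set of currents of ergodic equilibrium states is closed under taking midpoints. It is thus dense in $\mathcal S$, and we may choose $s_1\ne s_2$ with $\bar s\in\operatorname{int}\mathcal N$. Say that their first coordinates differ.

From now on, $(M,M')$ denotes the swapped pair. Put
$$\sigma(b)=\operatorname{sgn}V_1(b),\qquad Q_L=\sum_{b\in B_L}\sigma(b)D_1(b).$$
Swapping does not change $|V_1|$. So (9), applied before and after the swap, gives
$$\mathbb EQ_L=\kappa L^d\qquad\text{with }\kappa>0.\tag{10}$$

*Step 3: Rewiring.* Let $G_L$ be induced by $B_L$ and its $M$-partners. Take $\tau_L=M$ and $R=(0,1)^d$. Almost surely $s^\tau\equiv\bar s$, so this boundary condition is flexible.

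Let $g_L$ select $M'(b)$ if that edge lies in $G_L$, and $M(b)$ otherwise. Proposition 5.1(a) gives a fractional matching close to $g_L$. A fractional matching is a convex combination of perfect matchings. Hence some perfect matching $M^*$ of $G_L$ agrees with $M'$ at all but $o(L^d)$ vertices of $B_L$. Extend $M^*$ by $M$ outside $G_L$.

By the Lanford–Ruelle theorem, (8) almost surely holds for all finite modifications of $(M,M')$, and so for $(M^*,M')$. Its permutation $\pi^*$ equals $\pi$ off $B_L$ and fixes all but $o(L^d)$ points of $B_L$. The corresponding sum therefore satisfies $Q_L^*=o(L^d)$.

We compare $Q_L$ and $Q_L^*$. An orbit with $\sigma\ne0$ visits $B_L$ finitely often, and its contribution to $Q_L$ telescopes. The contribution is $\sigma$ times the first coordinate of
$$(\text{point following the last visit})-(\text{point of the first visit})-\sum_{\text{excursions}}(x(y')-x(y)).$$
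Here an excursion starts at $y\in\pi B_L\setminus B_L$ and first returns to $B_L$ at $y'$.

The infinite forward and backward ends outside $B_L$ are the same for $\pi$ and $\pi^*$, and so are the excursions. By (8), the sign $\sigma$ can be read off from either end of an orbit. The first two terms thus have the same total for $\pi$ and $\pi^*$, and
$$|Q_L-Q_L^*|\le2X_L,\qquad X_L:=\sum_{\text{excursions}}|x(y')-x(y)|.\tag{11}$$

*Step 4: Excursions are short.* Let $r\ge1$ bound $|D|$. For each signed coordinate vector $\mathbf n$, put $S_k=\mathbf n\cdot(x(\pi^kb)-x(b))$.

On the event that $S_k>0$ for all $k\ge1$, we have $\mathbf n\cdot V(b)>0$ almost surely. Indeed, by Birkhoff's theorem, this event recurs with positive frequency along the orbit. The integer $S$ increases by at least $1$ between consecutive occurrences.

Hence there is an almost surely finite $T(b)$ with the following property. For each $\mathbf n$, either $S_k\le0$ for some $1\le k\le T(b)$, or $S_k>r$ for all $k>T(b)$.

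An excursion starts at $\pi b$, where $b$ is within distance $r$ of a face of the cube. Suppose that $T(b)\le t$ and that $b$ is farther than $r(t+1)$ from all other faces. Then the orbit returns to $B_L$ within $t$ steps or never. Every excursion has displacement $O(L)$, so
$$\mathbb EX_L\le CtL^{d-1}+CL^d\max_{x(b)=0}\mathbb P(T(b)>t).$$
Thus $\mathbb EX_L=o(L^d)$. By (11), the bounded variables $L^{-d}Q_L$ tend to $0$ in probability. This contradicts (10). □

## 7. Proofs of the main theorem and the examples.

**Proof of Theorem 1.3.** *The limit (3).* By Proposition 1.1, only the lower bound is needed. Fix $s\in\mathcal A$. Let $K_i$ be the cubes of a grid of mesh $\rho$ whose closures lie in $R$, and let $s_i$ be the average of $s$ on $K_i$. Then
$$\varepsilon:=\Big|R\setminus\bigcup_iK_i\Big|+\sum_i\int_{K_i}|s-s_i|\to0\qquad\text{as }\rho\to0.$$
Let $\nu_i$ attain $\operatorname{ent}(s_i)$. For $y\in K_i$, let $\varphi(y)$ be the point of $\Phi$ with current $s(y)$ that is nearest to $\varphi^{\nu_i}$. Elsewhere, take any measurable lift of $s$.

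The distance of a point from a nonempty polyhedron is at most a constant times its violation of the defining constraints. The constant depends only on the constraint matrix (Hoffman [8]). Hence $|\varphi(y)-\varphi^{\nu_i}|\le C|s(y)-s_i|$ on $K_i$. Let $f_L$ be the fractional matchings that Proposition 5.1(b) provides for $\varphi$.

Define a random selection $Y^0$ by sampling $\nu_i$ on the black vertices in $LK_i$, independently over $i$, and using $\tau_L$ elsewhere. Its edge probabilities are within $C\varepsilon+o(1)$ of $f_L$ in the norm $\|\cdot\|$.

At each black vertex, modify $Y_b^0$ by an optimal coupling, so that the result $Y_b$ has the law given by $f_L$. Then $\mathbb EN_w=1$ for all $w$. The expected number of changes is at most $(C\varepsilon+o(1))L^d$.

The selection $Y^0$ has defects only outside the cubes or near their faces. Therefore
$$\sum_w\mathbb E|N_w-1|\le(C\varepsilon+o(1))L^d.$$
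Fano's inequality at each vertex, together with concavity, gives $H(Y^0\mid Y)\le(\omega(\varepsilon)+o(1))L^d$, where $\omega(0+)=0$. Hence
$$H(Y)\ge L^d\Big(\sum_i|K_i|\,h(\nu_i)-\omega(\varepsilon)-o(1)\Big).$$

Apply Proposition 1.2 with the tilted weights. This yields
$$\liminf_{L\to\infty} L^{-d}\log Z_L(\mu)\ge\sum_i|K_i|\operatorname{ent}(s_i)+\int_R\mu\cdot s-\omega(\varepsilon)-C\varepsilon\log(1/\eta)-C\eta.$$
By concavity, the first sum is at least $\operatorname{Ent}(s)-C\varepsilon$. Let $\rho\to0$ and then $\eta\to0$. This proves (3).

*Upper bound.* On a compact space, (3) implies the large deviation upper bound with the Legendre transform as rate function ([6], Theorem 4.5.3). By convex duality, this transform is the stated rate function. The same argument applies to $\mathbb P_L^\mu$. So, under $\mathbb P_L^\mu$, the current concentrates on the set $\mathcal S_\mu$ of maximizers in the definition of $\Lambda(\mu)$.

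*Lower bound.* Let $\mathcal U$ be a neighbourhood of $s\in\mathcal A$. Replacing $s$ by $(1-t)s+ts^0$ with small $t$, we may assume that $s\in\operatorname{int}\mathcal N$ almost everywhere. Put
$$\Gamma_\mu(s')=\int_R\big(P(\mu)-\mu\cdot s'-\operatorname{ent}(s')\big)\ge0.$$
We have $\operatorname{ent}(s)=\inf_\mu(P(\mu)-\mu\cdot s)$, and $P$ is Lipschitz. So there are continuous $\mu_j$ with $\Gamma_{\mu_j}(s)\to0$.

Every $s'\in\mathcal S_{\mu_j}$ satisfies $\Gamma_{\mu_j}(s')\le\Gamma_{\mu_j}(s)$. Consequently,
$$\int_R\Big(\operatorname{ent}\Big(\frac{s+s'}2\Big)-\frac{\operatorname{ent}(s)+\operatorname{ent}(s')}2\Big)\le\Gamma_{\mu_j}(s)\to0.$$
By Theorem 1.4 and the continuity of $\operatorname{ent}$, this forces $s'\to s$ in measure, uniformly over $s'\in\mathcal S_{\mu_j}$. In particular, $\mathcal U$ is a neighbourhood of $\mathcal S_{\mu_j}$ for large $j$.

Now undo the Esscher transform on arbitrarily small neighbourhoods of $\mathcal S_{\mu_j}$. This gives
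$$\liminf_{L\to\infty} L^{-d}\log\mathbb P_L(J_M\in\mathcal U)\ge\Lambda(\mu_j)-\Lambda(0)-\sup_{s'\in\mathcal S_{\mu_j}}\int_R\mu_j\cdot s'=\inf_{\mathcal S_{\mu_j}}\operatorname{Ent}-\Lambda(0).$$
The right-hand side tends to $\operatorname{Ent}(s)-\Lambda(0)$. □

**Proof of Corollary 2.1.** Here $\mathcal N$ is an affine image of the cross-polytope. A proper face of dimension $k-1$ corresponds to a set of $k$ unit vectors, no two of them opposite. Laws with current in this face use only edges that point from black to white in these directions.

The components of the resulting subgraph are translates of one $k$-regular graph $H_k$, which is periodic under a lattice of rank $k-1$. Independent copies maximize the entropy, so $\operatorname{ent}$ on the face is the entropy function of $H_k$. By Theorem 1.4, $\operatorname{ent}$ is strictly concave in the relative interior of every face of dimension at least $2$, including $\mathcal N$ itself.

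Since $d\ge3$, every edge of $\mathcal N$ lies in a triangular face. There $H_3$ is the honeycomb lattice and, in barycentric coordinates,
$$\operatorname{ent}=-\frac1\pi\sum_{i=1}^3\int_0^{\pi p_i}\log|2\sin\vartheta|\,d\vartheta;$$
see [5, 9]. The inward derivative is $+\infty$ on the open sides of the triangle. Hence $\operatorname{ent}$ has no supergradient on the open edges of $\mathcal N$. At such a point, its derivative towards any point of $\operatorname{int}\mathcal N$ is $+\infty$ ([12], Theorem 23.3).

Suppose that two maximizers differ on a set of positive measure. Their midpoint $s$ is also a maximizer, and $\operatorname{ent}$ is affine between their values almost everywhere. So, on that set, $s$ takes values in open edges of $\mathcal N$. By monotone convergence,
$$t^{-1}\big(\operatorname{Ent}((1-t)s+ts^0)-\operatorname{Ent}(s)\big)\to+\infty\qquad\text{as }t\downarrow0.$$
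This contradicts maximality. The exponential estimate follows from Theorem 1.3. □

**Proof of Corollary 2.2.** The permutations are the perfect matchings of the graph on two copies of $\mathbb Z^d$ with edges $(y,y+a)$, $a\in A$. A periodic permutation is determined by its restriction to $B_N$, which gives the upper bound.

For the lower bound, let $\nu$ be a measure of maximal entropy. Restrict it to $B_N$ and project the selected edges to the torus $\mathbb Z^d/N\mathbb Z^d$. By invariance, $\mathbb EN_w=1$ for all $w$. Defects occur at only $O(N^{d-1})$ vertices, and $H(Y)\ge N^dh(\nu)$. Proposition 1.2 with $\eta=1/N$ gives
$$\log p_N\ge N^dh(\nu)-O(N^{d-1}\log N).\qquad\square$$
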